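\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tR}{\tilde{\mathcal{R}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Second order eigenvalue lifting, Wegner estimates and localization for alloy type potentials of changing sign}
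\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Anderson localization and strong dynamical localization at the bottom of the spectrum for alloy type Schr\"odinger operators on $\RR^d$, $d\ge2$, whose single-site potential may change sign. The coupling constants may have any compactly supported law which is not concentrated on two points. No density, symmetry or smallness is required. We apply scale-free unique continuation to second order variations of the potential and obtain (i) an eigenvalue lifting estimate and (ii) a Wegner estimate, both without monotonicity.
\end{abstract}

\section{Introduction}

We prove \emph{localization} near the spectral minimum of
\[
H_\omega=-\Delta+V_0+\sum_{k\in\ZZ^d}\omega_k\,u(\cdot-k)
\]
for single-site potentials $u$ \emph{of changing sign}. The law of the independent couplings $\omega_k$ only needs a compact support with at least three points. In particular it may be purely atomic.

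A proof of localization by multi-scale analysis needs an initial scale estimate and a Wegner estimate. If $u\ge0$, both rest on the fact that eigenvalues increase with the couplings. In that case Bourgain and Kenig \cite{BK05} treated Bernoulli couplings by quantitative unique continuation, and Germinet and Klein \cite{GK13} treated every non-degenerate law with compact support. The introduction of \cite{GK13} names the case of indefinite $u$ as an open problem: unique continuation is available there, but does not seem to control resonances.

The known results for indefinite $u$ in dimension $d\geq 2$ need additional structure. Klopp \cite{Kl95} and Hislop and Klopp \cite{HK02} proved Wegner estimates outside the spectrum of the background operator by differentiating with respect to the couplings, which requires a regular density. Generalized step functions $u$ are studied in \cite{Ve02,LPTV15}, again with densities. Initial scale estimates were obtained for laws with thin tails \cite{Kl95} and at weak disorder \cite{Kl02}. For reflection symmetric potentials, Klopp and Nakamura \cite{KN09,KN10} identified the configurations which produce the spectral minimum and derived Lifshitz tails. Without symmetry these configurations are unknown, and we will not need to know them. The one-dimensional problem was solved by Damanik, Sims and Stolz \cite{DSS02}.

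Our starting point is the work of Naki\'c, T\"aufer, Tautenhahn and Veseli\'c \cite{NTTV}. Their scale-free unique continuation principle shows that a positive perturbation on equidistributed balls lifts eigenvalues by an amount independent of the volume. They turn this into Wegner and initial scale estimates for monotone models. For a perturbation $W$ of changing sign, the first variation $\langle\psi,W\psi\rangle$ can vanish. The second variation, however, is a quadratic form in $W\psi$. It is definite wherever the operator is locally positive, and unique continuation bounds $W\psi$ from below. Three points in the support of the law suffice to detect a second derivative.

This observation gives the initial scale estimate quickly; the passage from lifting to that estimate is as in Seelmann and T\"aufer \cite{ST20}. The Wegner estimate takes more work, because the antichain argument of \cite{BK05,DS20,LLZ26} relies on monotonicity. We reveal the couplings slab by slab and show that nearly every slab removes one resonance with a probability bounded from below. Removing resonances by successive trials is an idea of Imbrie \cite{Im21} for the lattice Anderson model with discrete disorder; see also the martingale argument for a hierarchical model in \cite{LSZ26}. Our selection of slabs with controlled growth is related to the dominating boxes of \cite{RV13}.

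The results are stated in \S\ref{s:results}. The lifting and initial scale estimates are proven in \S\ref{s:lift}, the Wegner estimate in \S\ref{s:wegner}, and localization in \S\ref{s:loc}.

\section{Results}\label{s:results}
\subsection{Model and eigenvalue lifting}

Let $d\ge2$ and $u_k=u(\cdot-k)$. We make the following assumptions.
\begin{enumerate}[(A)]
\item $V_0$ is real, bounded and $\ZZ^d$-periodic.
\item $u$ is real, bounded and compactly supported, and one of the functions $u$, $-u$ is bounded below by a positive constant on some ball.
\item The $\omega_k$ are independent with a common law $\mu$, whose support is compact and contains at least three points.
\end{enumerate}
Every nonzero $u\in C_{\rm c}(\RR^d;\RR)$ satisfies (B). We denote by $E_0$ the minimum of the almost sure spectrum and by $\mathcal N$ the integrated density of states. Fix points $a_1<a_2<a_3$ of $\supp\mu$ with $\supp\mu\subset[a_1,a_3]$, and put
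\[
\kappa=\tfrac13\min\{a_2-a_1,a_3-a_2\},\quad I_i=[a_i-\kappa,a_i+\kappa]\cap[a_1,a_3],\quad p=\min_i\mu(I_i)>0 .
\]
A \emph{configuration} is any $\sigma\in[a_1,a_3]^{\ZZ^d}$.

Let $\Lambda_L(x)=x+(-L/2,L/2)^d$ and $\Lambda_L=\Lambda_L(0)$. If $L$ is an odd integer and $x\in\ZZ^d$, we call $\Lambda_L(x)$ a \emph{box}. We call $\Lambda_1(x)$ a \emph{cell} and write $\chi_x$ for its indicator function. Distances between lattice points are taken in the maximum norm. Finally, $H_{\sigma,\Lambda}$ is the Dirichlet restriction of $H_\sigma$ to $\Lambda$, and $\cR_{\sigma,\Lambda}=(H_{\sigma,\Lambda}-E)^{-1}$.

\begin{theorem}[Eigenvalue lifting]\label{thm:lift}
There are $C,G_0>0$ with the following property. Let $G\ge G_0$ and $L/G$ be odd integers. Let $\sigma$ be a configuration such that each cube $\Lambda_{G/2}(j)$, $j\in(G\ZZ)^d\cap\Lambda_L$, contains a site $k$ with $\sigma_k\in I_2$. Then
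\[
H_{\sigma,\Lambda_L}\ge E_0+\exp(-CG^{4/3}\ln G).
\]
\end{theorem}

\begin{corollary}[Initial scale estimate]\label{cor:ise}
Let $q>0$ and let $L$ be odd and sufficiently large. With probability at least $1-L^{-q}$ we have $H_{\omega,\Lambda_L}\ge E_0+2L^{-1/2}$, even after $\omega_0$ is replaced by an arbitrary number in $[a_1,a_3]$. Moreover, $\mathcal N(E_0+\eps)=O(\eps^q)$ as $\eps\downarrow0$.
\end{corollary}

\subsection{Wegner estimate and localization}

\begin{definition}
A box $\Lambda$ of side $L$ is \emph{good} for a configuration $\sigma$ at an energy $E$ if
\[
\|\cR_{\sigma,\Lambda}\|\le\e^{L^{1/5}}\quad\text{and}\quad\|\chi_x\cR_{\sigma,\Lambda}\chi_y\|\le\e^{-L^{1/2}}
\]
for all $x,y\in\Lambda\cap\ZZ^d$ with $|x-y|\ge L/10$.
\end{definition}

\begin{theorem}[Wegner estimate]\label{thm:wegner}
There is $E_*>E_0$ such that for each $q>0$, all sufficiently large odd $L$ and all $E\in[E_0-1,E_*]$, the box $\Lambda_L$ is good at $E$ with probability at least $1-L^{-q}$. The threshold for $L$ does not depend on $E$. In particular,
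\[
\PP\bigl(\dist(E,\spec H_{\omega,\Lambda_L})<\e^{-L^{1/5}}\bigr)\le L^{-q}.
\]
\end{theorem}

\begin{theorem}[Localization]\label{thm:loc}
Let $E_0<E_1<E_*$ and $I=[E_0,E_1]$. Almost surely, the spectrum of $H_\omega$ in $I$ is pure point and the corresponding eigenfunctions decay exponentially. For every $\nu>0$,
\begin{equation}\label{eq:dyn}
\EE\sup_{t\in\RR}\bigl\||x|^\nu\e^{-\mathrm itH_\omega}\chi_I(H_\omega)\chi_0\bigr\|<\infty .
\end{equation}
\end{theorem}

By Corollary~\ref{cor:ise}, $\mathcal N$ has no jump at $E_0$. Hence $E_0$ is not isolated in the spectrum, and $I$ carries a positive density of states.

\begin{remark}[Previous results]
To our knowledge, Theorem~\ref{thm:loc} is new already for the uniform law on an interval. For indefinite $u$ and atomic laws we know of no earlier result on spectral localization in dimension $d\ge2$, even under symmetry assumptions.
\end{remark}

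\begin{remark}[Two-point laws]
Corollary~\ref{cor:ise} is false if two-point laws are admitted; this effect was observed in \cite{KN09}. Let $\phi>0$ be smooth with $0\ne\phi-1\in C_{\rm c}^\infty(\Lambda_1)$. Take $V_0=0$, $u=\Delta\phi/\phi$ and $\supp\mu=\{0,1\}$. The function $\Phi=\prod_k\phi(\cdot-k)^{\omega_k}$ is bounded above and below by positive constants, and
\[
\langle\Phi f,H_\omega\Phi f\rangle=\int\Phi^2|\nabla f|^2 .
\]
By the min-max principle, $E_0=0$ and $\mathcal N(\eps)$ is comparable to $\eps^{d/2}$. We do not decide for which indefinite $u$ a two-point law leads to localization.
\end{remark}

\section{Proof of eigenvalue lifting and initial scale estimate}\label{s:lift}

All functions are real valued from now on. We write $\|f\|_U=\|f\|_{L^2(U)}$, and $M[f]$ for the quadratic form of an operator $M$. After shifting $V_0$ we have $E_0=0$. After possibly replacing $(u,\omega)$ by $(-u,-\omega)$, we have $u\ge u_->0$ on a ball $B(z,2\delta)$ with $\delta\le1/24$. Fix an odd $r_u$ with $\supp u\subset\Lambda_{r_u}$, and $\zeta\in C_{\rm c}^\infty(B(z,2\delta);[0,1])$ with $\zeta=1$ on $B(z,\delta)$. The constants $C,c>0$ depend only on the model, unless indicated otherwise.

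\subsection{Unique continuation}

We use two published estimates.

\begin{proposition}[{\cite[Corollary 2.3]{NTTV}}]\label{prop:sf}
Let $G>2\delta$ and let $L/G$ be an odd integer. Let $W$ be a union of balls of radius $\delta$, one inside each cube $\Lambda_G(j)$, $j\in(G\ZZ)^d\cap\Lambda_L$. Let $H=-\Delta+V$ on $\Lambda_L$ with Dirichlet conditions and bounded $V$. There is $N_d$, depending only on $d$, such that for $b\ge0$ and $f\in\Ran\chi_{(-\infty,b]}(H)$
\[
\|f\|_W^2\ge(\delta/G)^{N_d(1+G^{4/3}\|V\|_\infty^{2/3}+G\sqrt b)}\|f\|^2 .
\]
\end{proposition}

Let $H=H_{\sigma,\Lambda_L}$, $|E|\le1$ and $G\ge2$. For $f$ in the domain of $H$ we have $\|\chi_{(2,\infty)}(H)f\|\le\|(H-E)f\|$. So the proposition with $b=2$ yields
\begin{equation}\label{eq:sf}
\|f\|\le\e^{CG^{4/3}\ln G}\bigl(\|f\|_W+\|(H-E)f\|\bigr).
\end{equation}

\begin{proposition}[{\cite[Theorem 3.4]{BK13}}]\label{prop:bk}
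Let $\psi\in H^2(\Omega)$ solve $\Delta\psi=V\psi$ in an open set $\Omega$, with bounded $V$. Let $\Theta\subset\Omega$ be bounded and measurable with $\|\psi\|_\Theta>0$. Assume that $\dist(x_0,\Theta)\ge\delta$, that $Q=\sup_{y\in\Theta}|y-x_0|\ge1$, and that $B(x_0,6Q+2)\subset\Omega$. Then, with $m_d$ depending only on $d$,
\[
\|\psi\|_{B(x_0,\delta)}^2\ge(\delta/Q)^{m_d(1+\|V\|_\infty^{2/3})(Q^{4/3}+\ln(\|\psi\|_\Omega/\|\psi\|_\Theta))}\|\psi\|_\Theta^2 .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:lift} and Corollary~\ref{cor:ise}}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
For $f\in C_{\rm c}^\infty(\RR^d)$, the number $H_\omega[f]$ is an affine function of finitely many couplings and is almost surely nonnegative. It is therefore nonnegative on the convex hull of the support of their joint law. Thus $H_{\sigma'}\ge0$ for every configuration $\sigma'$.

Let $G_0=4r_u$. Choose $k_j\in\Lambda_{G/2}(j)$ with $\sigma_{k_j}\in I_2$ and put $F=\sum_ju_{k_j}$. The summands have disjoint supports. Adding or subtracting $\kappa$ at all sites $k_j$ again gives a configuration. Hence $H=H_{\sigma,\Lambda_L}$ satisfies $H\pm\kappa F\ge0$, and polarization gives
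\begin{equation}\label{eq:cs}
\kappa|\langle g,Ff\rangle|\le H[g]^{1/2}H[f]^{1/2},\qquad f,g\in H_0^1(\Lambda_L).
\end{equation}

Let $f$ be a normalized ground state of $H$, with eigenvalue $\lambda$. We may assume $\lambda\le1$. For $g=\sum_j\zeta(\cdot-k_j)f$ we have $H[g]\le C$. With $W=\bigcup_jB(k_j+z,\delta)$, Ineqs.~\eqref{eq:cs} and \eqref{eq:sf} give
\[
C\sqrt\lambda\ge\langle g,Ff\rangle\ge u_-\|f\|_W^2\ge\e^{-CG^{4/3}\ln G}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ise}]
Let $G$ be the least odd integer with $G^d\ge D\ln L$, and let $L'$ be the least odd multiple of $G$ with $L'\ge L$. Consider the event that each cube $\Lambda_{G/2}(j)$, $j\in(G\ZZ)^d\cap\Lambda_{L'}$, contains a site $k\ne0$ with $\omega_k\in I_2$. Its complement has probability at most $(2L)^d(1-p)^{(G/4)^d}$, which is at most $L^{-q}$ if $D=D(q)$ is large.

On this event, Theorem~\ref{thm:lift} and domain monotonicity give
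\[
H_{\omega,\Lambda_L}\ge\exp\bigl(-C_q(\ln L)^{4/(3d)}\ln\ln L\bigr)
\]
for any value of $\omega_0$. Since $4/(3d)<1$, this exceeds $2L^{-1/2}$ for large $L$.

The IMS formula with boxes of side $L$, together with the Weyl bound, gives $\mathcal N(\eps)\le C\,\PP(\min\spec H_{\omega,\Lambda_L}\le\eps+CL^{-2})$ for $\eps\le1$. Now choose $L$ of order $1/\eps$.
\end{proof}

\section{Proof of Wegner estimate}\label{s:wegner}

The proof is an induction on scales at a fixed energy $E$. Put
\[
m=20(d+1),\qquad\alpha=8m,\qquad q_0=\alpha(d+2)+2 .
\]

\begin{proposition}\label{prop:step}
There are numbers $L_*$ and $\ell_*(J)$, $J\in\NN$, with the following property. Let $L_0\ge L_*$ and $L$ be odd, let $-1\le E\le L_0^{-1/2}$, and let $\ell$ be the largest odd integer below or equal to $L^{1/\alpha}$. Assume $\ell\ge\max\{L_0,\ell_*(J)\}$ and
\begin{equation}\label{eq:hyp}
\PP(\Lambda_{\ell'}\text{ is not good})\le(\ell')^{-q_0}
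\end{equation}
for all odd $\ell'\in[L_0,\ell]$. Then $\PP(\Lambda_L\text{ is not good})\le2L^{-J}$.
\end{proposition}

Until the end of its proof we work under these assumptions and write $\Lambda=\Lambda_L$. From \S\ref{ss:matrix} on, constants may also depend on $J$. They never depend on $L_0$, $L$ or $E$. We set $K=\e^{\ell^{1/3}}$. Since $L\le(2\ell)^\alpha$, powers of $L$ are negligible compared with stretched exponentials of $\ell$.

\subsection{Good boxes and convexity}

For $x\in\Lambda\cap\ZZ^d$ let $\Lambda[x]\subset\Lambda$ be the box of side $\ell$ whose center is closest to $x$ in each coordinate. For a union of cells $U\subset\Lambda$, let $U^+$ be the union of the cells of $\Lambda$ whose centers have distance at most $\ell$ from the center of a cell of $U$.

\begin{lemma}\label{lem:good}
Assume that $\Lambda[x]$ is good for $\sigma$ for each cell $\Lambda_1(x)$ of $U$. Then every $f$ in the domain of $H=H_{\sigma,\Lambda}$ satisfies
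\[
\|f\|_U\le\e^{2\ell^{1/5}}\|(H-E)f\|_{U^+}+\e^{-\ell^{1/2}/2}\|f\|_{U^+}.
\]
\end{lemma}

\begin{proof}
Let $\theta$ be a smooth cutoff on $\Lambda[x]$ with uniformly bounded derivatives. We take it equal to $0$ within distance $1$ of $\partial\Lambda[x]\setminus\partial\Lambda$, and equal to $1$ beyond distance $2$ from that set. Then
\[
\theta f=\cR_{\sigma,\Lambda[x]}\bigl(\theta(H-E)f-[\Delta,\theta]f\bigr).
\]
The commutator is supported at distance at least $\ell/3$ from $x$. By Caccioppoli's inequality its norm is at most $C\|f\|_{\Lambda[x]}+C\|(H-E)f\|_{\Lambda[x]}$. Multiply by $\chi_x$, use that $\Lambda[x]$ is good, and sum the squares over $x$. Each point lies in at most $(2\ell)^d$ of the boxes $\Lambda[x]$.
\end{proof}

Let $\ell_i=\min\{3^iL_0,\ell\}$ for $0\le i\le i_*$, where $i_*$ is the first index with $\ell_{i_*}=\ell$.

\begin{definition}
A site $k$ is \emph{tame} for $\sigma$ if all boxes $\Lambda_{\ell_i}(k)$ are good, and if $H_{\sigma',\Lambda_{L_0}(k)}\ge2L_0^{-1/2}$ for every configuration $\sigma'$ which differs from $\sigma$ at most at $k$.
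\end{definition}

Tameness depends only on the couplings within distance $\ell/2+r_u$ of $k$. By Ineq.~\eqref{eq:hyp} and Corollary~\ref{cor:ise}, a given site is tame with probability at least $3/4$ if $L_*$ is large. Put $Q_k=\Lambda_{r_u}(k)$, $Q_k'=\Lambda_{r_u+2}(k)$ and
\[
\|f\|_{-1}=\sup\{\langle f,\varphi\rangle:\varphi\in H_0^1(Q_k'),\ \|\varphi\|_{H^1}\le1\}.
\]
The next lemma replaces monotonicity.

\begin{lemma}\label{lem:convex}
Let $k$ be tame for $\sigma$ and $\Lambda_\ell(k)\subset\Lambda$. Let $\tilde H=H_{\sigma,\Lambda}+\Pi$, where $\Pi$ is bounded, symmetric and vanishes on $L^2(\Lambda_\ell(k))$. Assume that $\tR=(\tilde H-E)^{-1}$ has norm at most $K$. Then $\tilde H+\tau u_k-E$ is invertible whenever $\sigma_k+\tau\in[a_1,a_3]$. For these $\tau$ and all $v\in L^2(\Lambda)$,
\[
\frac{\mathrm d^2}{\mathrm d\tau^2}\langle v,(\tilde H+\tau u_k-E)^{-1}v\rangle\ge cL_0^{-3/2}\|u_k\tR v\|_{-1}^2 .
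\]
\end{lemma}

\begin{proof}
We first show that $\tR$ is positive on $Q_k$. Let $\cR_i=\cR_{\sigma,\Lambda_{\ell_i}(k)}$ for $i\le i_*$, and $\cR_{i_*+1}=\tR$. Let $f\in L^2(Q_k)$. Take a cutoff $\theta$ at the boundary of $\Lambda_{\ell_i}(k)$ as before, and set $w=[\Delta,\theta]\cR_if$. Then $\cR_{i+1}f=\theta\cR_if+\cR_{i+1}w$, and by symmetry
\[
\cR_{i+1}[f]-\cR_i[f]=\langle\theta\cR_if+\cR_{i+1}w,w\rangle .
\]
Let $S$ be the boundary layer of width $4$ in $\Lambda_{\ell_i}(k)$. By Caccioppoli's inequality, the right hand side has modulus at most $C(1+\|\cR_{i+1}\|)\|\cR_if\|_S^2$. For $\varphi\in L^2(S)$, the same inequality near $Q_k$ gives
\[
|\langle f,\cR_i\varphi\rangle|\le C\|f\|_{-1}\|\cR_i\varphi\|_{Q_k'}\le C\ell_i^d\e^{-\ell_i^{1/2}}\|f\|_{-1}\|\varphi\| .
\]
Since $\|\cR_{i+1}\|\le\e^{(3\ell_i)^{1/3}}$, summation over $i$ yields
\[
|\tR[f]-\cR_0[f]|\le\e^{-L_0^{1/2}}\|f\|_{-1}^2 .
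\]
The operator $h_0=H_{\sigma,\Lambda_{L_0}(k)}-E$ is at least $L_0^{-1/2}$, and $h_0[\varphi]\le C\|\varphi\|_{H^1}^2$. Hence $\|f\|_{-1}^2\le C\cR_0[f]$ by the Cauchy--Schwarz inequality. For $g=\chi_{Q_k}\tR\chi_{Q_k}$ we conclude
\begin{equation}\label{eq:g}
c\|f\|_{-1}^2\le g[f]\le(1+L_0^{-1})\,\cR_0[f],\qquad f\in L^2(Q_k).
\end{equation}

Now put $Y=g^{1/2}u_kg^{1/2}$, so that $\|Y\|\le CL_0^{1/2}$. Tameness gives $h_0+\tau u_k\ge L_0^{-1/2}$. Since $u_k$ is bounded, this implies $h_0+\tau u_k\ge cL_0^{-1/2}h_0$. By the upper bound in \eqref{eq:g} we can factor $g^{1/2}=\chi_{Q_k}\cR_0^{1/2}Z$ with $\|Z\|^2\le1+L_0^{-1}$. Therefore
\[
\tau Y=Z^*\bigl(\tau\cR_0^{1/2}u_k\cR_0^{1/2}\bigr)Z\ge-(1+L_0^{-1})(1-cL_0^{-1/2})>-1
\]
if $L_*$ is large. This proves invertibility.

With $\psi=\tR v$ and $y=g^{1/2}u_k\psi$, the resolvent identity reads
\[
\langle v,(\tilde H+\tau u_k-E)^{-1}v\rangle=\langle v,\psi\rangle-\tau\langle\psi,u_k\psi\rangle+\tau^2\langle y,(1+\tau Y)^{-1}y\rangle .
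\]
The second derivative is $2\langle y,(1+\tau Y)^{-3}y\rangle\ge cL_0^{-3/2}\|y\|^2$. The lower bound in \eqref{eq:g} finishes the proof.
\end{proof}

\subsection{Counting resonances}

For symmetric matrices $M$ and $A>0$, let $n(M,A)$ be the number of eigenvalues of $A^{-1/2}MA^{-1/2}$ in $[-1,1]$.

\begin{lemma}\label{lem:count}
Let $0<\gamma\le1/4$, $\pm(M'-M)\le\gamma A$ and $0<A'\le\gamma^2A$. Then $n(M',A')\le n(M,A)$. The inequality is strict if there are $v\ne0$ and $\vartheta\in[-1,1]$ with
\[
Mv=\vartheta Av\quad\text{and}\quad|M'[v]|\ge4\gamma^2A[v].
\]
\end{lemma}

\begin{proof}
After a change of basis, $A$ is the identity. Let $\mathcal P_\pm$ be the spectral subspace on which $\pm M>1$. The form $\pm M'-A'$ is positive definite on $\mathcal P_\pm$, which gives the first claim by the min-max principle.

Now let $\|v\|=1$ and, say, $M'[v]\ge4\gamma^2$. For $f\in\mathcal P_+$ and $s\in\RR$ we have $\langle f,v\rangle=\langle f,Mv\rangle=0$, and so
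\[
(M'-A')[f+sv]\ge\tfrac12\|f\|^2-2\gamma|s|\|f\|+3\gamma^2s^2 .
\]
Thus $M'-A'$ is positive definite on $\mathcal P_+\oplus\RR v$, which has one more dimension than $\mathcal P_+$.
\end{proof}

\subsection{Reduction to a matrix}\label{ss:matrix}

Let $\omega'$ be an independent copy of $\omega$. A \emph{splice} is the configuration which equals $\omega'_k$ when the first coordinate $k_1$ lies in a given interval, and $\omega_k$ otherwise. The empty interval is allowed. Every splice has the law of $\omega$.

A box of side $\ell$ in $\Lambda$ is \emph{defective} if it fails to be good for some splice. At most $4\ell^2$ splices are distinct near the box, so this has probability at most $4\ell^{2-q_0}$. Boxes whose centers are at least $2\ell$ apart are independent. The probability of finding $J$ such defective boxes is at most $(4L^d\ell^{2-q_0})^J\le L^{-J}$.

For $X\subset\Lambda\cap\ZZ^d$ with $1\le|X|\le J$, let $\mathcal E_X$ be the event that every defective box has its center within distance $2\ell$ of $X$. We have shown
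\begin{equation}\label{eq:EX}
\PP\Bigl(\bigcup_X\mathcal E_X\Bigr)\ge1-L^{-J}.
\end{equation}

Fix $X$. We do not condition on $\mathcal E_X$. The \emph{core} $\cC$ is the union of the cells of $\Lambda$ whose centers are within distance $3\ell$ of $X$. Define
\[
\rho(k)=\min_{y\in X}|k_1-y_1|,\qquad\Lambda^r=\bigcup_{x\in\Lambda\cap\ZZ^d,\ \rho(x)\ge r}\Lambda_1(x),\qquad R=\ell^m .
\]
For $r\ge R$, let $\omega^{[r]}$ equal $\omega_k$ if $\rho(k)\le r+2\ell$, and $\omega'_k$ otherwise. Near each box of side $\ell$ it coincides with a splice.

Subdivide the cells of $\cC$ into cubes of a small fixed side $b$, chosen in the next proof. Let $P$ be the orthogonal projection onto the space $\mathcal V$ of functions which vanish outside $\cC$ and are constant on each small cube. Then $n:=\dim\mathcal V\le C\ell^d$. For $t\in[1,2]$ put
\[
\tR_\sigma=(H_{\sigma,\Lambda}+tP-E)^{-1}.
\]

\begin{definition}
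A configuration $\sigma$ is \emph{admissible} if $\|\tR_\sigma\|\le K$ and $\Lambda[x]$ is good for $\sigma$ for every cell $\Lambda_1(x)$ outside $\cC$.
\end{definition}

\begin{lemma}\label{lem:t}
On $\mathcal E_X$, the set of $t\in[1,2]$ for which $\omega$ and all $\omega^{[r]}$, $r\in[R,2R]\cap\ZZ$, are admissible has measure at least $1/2$.
\end{lemma}

\begin{proof}
Let $\sigma$ be one of these configurations. The condition on the boxes holds on $\mathcal E_X$. Let $f$ be a normalized eigenfunction of $H_{\sigma,\Lambda}+tP$ with eigenvalue within $1/K$ of $E$. Then $\|\nabla f\|\le C$. By Poincar\'e's inequality, $\|f\|_\cC\le\|Pf\|+1/2$ if $b$ is small enough. Lemma~\ref{lem:good} with $U=\Lambda\setminus\cC$ gives
\[
1\le\|Pf\|+\tfrac12+\e^{2\ell^{1/5}}\bigl(K^{-1}+2\|Pf\|\bigr)+\e^{-\ell^{1/2}/2},
\]
so $\|Pf\|^2\ge\e^{-6\ell^{1/5}}$.

Each eigenvalue is nondecreasing in $t$. By the Feynman--Hellmann formula, its derivative is almost everywhere at least $\e^{-6\ell^{1/5}}$ while it is within $1/K$ of $E$. At most $CL^d$ eigenvalues can come this close to $E$. The exceptional $t$ for all configurations together thus have measure at most $CRL^d\e^{6\ell^{1/5}}/K\le1/2$.
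\end{proof}

Fix $t$. For admissible $\sigma$ we define symmetric matrices on $\mathcal V$ by
\[
M^\sigma=t^{-1}-P\tR_\sigma P,\qquad T_r^\sigma[v]=\|\tR_\sigma v\|_{\Lambda^r}^2 .
\]
Direct computation gives
\begin{equation}\label{eq:BS}
(H_{\sigma,\Lambda}-E)\tR_\sigma v=tM^\sigma v,\qquad\cR_{\sigma,\Lambda}=\tR_\sigma+\tR_\sigma P(M^\sigma)^{-1}P\tR_\sigma ,
\end{equation}
the second identity being valid whenever $M^\sigma$ is invertible. In particular, $\tR_\sigma v$ solves the eigenvalue equation outside the core. So Lemma~\ref{lem:good} yields
\begin{equation}\label{eq:decay}
T_{r+\ell}^\sigma\le\e^{-\ell^{1/2}}T_r^\sigma,\qquad r\ge R/2 .
\end{equation}

\begin{lemma}\label{lem:comp}
Let $r\ge R/2$, and let $\sigma,\sigma'$ be admissible and equal on $\{\rho\le r+2\ell\}$. Then for $v\in\mathcal V$ and $r'\le r$
\[
\|(\tR_{\sigma'}-\tR_\sigma)v\|^2\le\e^{-\ell^{1/2}/2}T_r^\sigma[v],\qquad\pm(M^{\sigma'}-M^\sigma)\le T_r^\sigma,\qquad\tfrac14T_{r'}^\sigma\le T_{r'}^{\sigma'}\le4T_{r'}^\sigma .
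\]
\end{lemma}

\begin{proof}
The difference $D$ of the two potentials is bounded by $C$ and supported in $\Lambda^{r+\ell}$. We have
\[
\tR_{\sigma'}-\tR_\sigma=-\tR_{\sigma'}D\tR_\sigma,\qquad(M^{\sigma'}-M^\sigma)[v]=\langle\tR_{\sigma'}v,D\tR_\sigma v\rangle .
\]
The first claim follows from \eqref{eq:decay} and $\|\tR_{\sigma'}\|\le K$. It implies the third, and then \eqref{eq:decay} gives the second.
\end{proof}

\subsection{Removing one resonance}

We fix the parameters
\[
h=30d\ell,\quad s=h\lfloor R^{2/3}/h\rfloor,\quad N=\lfloor R^{1/3}/2\rfloor,\quad\gamma=\e^{-R^{3/5}},\quad\eps=\e^{-R^{7/5}},
\]
and an offset $o\in\{0,h,\dots,s-h\}$. For $0\le j\le N$ let $r_j=R+o+js\le2R$ and $\sigma^j=\omega^{[r_j]}$. If $\sigma^j$ is admissible, put
\[
M_j=M^{\sigma^j},\quad T_j=T_{r_j}^{\sigma^j},\quad A_j=\gamma^{-1}(T_j+\gamma^{2j}\eps),\quad n_j=n(M_j,A_j).
\]
Suppose that $\sigma^j$ and $\sigma^{j+1}$ are both admissible. Lemma~\ref{lem:comp} and Ineq.~\eqref{eq:decay} give
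\[
\pm(M_{j+1}-M_j)\le\gamma A_j,\qquad T_{j+1}\le4\e^{-s\ell^{-1/2}}T_j\le\gamma^2T_j .
\]
Hence $A_{j+1}\le\gamma^2A_j$, Lemma~\ref{lem:count} applies, and $n_{j+1}\le n_j$.

A \emph{gap} of step $j$ is a maximal set of consecutive integers $k_1\in(-L/2,L/2)$ on which $\rho\ge r_j$. We call the step \emph{wide} if every gap has at least $20\ell$ elements. There are at most $J+1$ gaps, and from one step to the next each of them disappears or loses at least $s$ elements. So at most $J+1$ steps are not wide.

For $0\le j<N$, let $\xi_j=1$ if all of the following conditions hold, and $\xi_j=0$ otherwise.
\begin{enumerate}[(a)]
\item Step $j$ is wide.
\item $\sigma^j$ and $\sigma^{j+1}$ are admissible.
\item $T_{r_j-h}^{\sigma^j}+\eps\le16\,\e^{\sqrt R}(T_j+\eps)$.
\item $n_{j+1}=n_j\ge1$.
\end{enumerate}
Let $\mathcal F_j$ be the $\sigma$-algebra generated by $\omega'$ and by the $\omega_k$ with $\rho(k)\le r_j+2\ell$. Then $\xi_j$ is $\mathcal F_{j+1}$-measurable.

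\begin{proposition}\label{prop:trial}
We have $\PP(\xi_j=1\mid\mathcal F_j)\le1-p/4$.
\end{proposition}

\begin{proof}
Fix the variables which generate $\mathcal F_j$. We may assume that (a) and (c) hold, that $\sigma^j$ is admissible and that $n_j\ge1$. Choose a unit vector $v\in\mathcal V$ with $M_jv=\vartheta A_jv$ and $|\vartheta|\le1$. Put $\psi=\tR_{\sigma^j}v$ and $\beta=\|\psi\|_{\Lambda^{r_j}}$.

\emph{Step 1: the tail $\beta$ is not too small.} Choose $G\in[10JR,40JR]$ with $L/G$ odd. Each cube of side $G$ in $\Lambda$ contains a $\delta$-ball which lies in $\Lambda^{2R}$. By \eqref{eq:sf} and \eqref{eq:BS},
\[
1=\|tM_jv+tP\psi\|\le\e^{CR^{4/3}\ln R}\bigl(\beta+\|M_jv\|\bigr).
\]
Moreover,
\[
\|M_jv\|^2\le\|A_j\|\,A_j[v]\le2\gamma^{-2}K^2(\beta^2+\eps).
\]
It follows that $\beta^2+\eps\ge\e^{-CR^{4/3}\ln R}\ge2\eps$. Thus $\beta^2\ge\eps$, and
\begin{equation}\label{eq:thr}
4\gamma^2A_j[v]\le8\gamma\beta^2 .
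\end{equation}

\emph{Step 2: choice of a site.} By \eqref{eq:decay} there is a cell $\Theta=\Lambda_1(x)$ with $r_j\le\rho(x)<r_j+\ell$ and $\|\psi\|_\Theta\ge2L^{-d}\beta$. The coordinate $x_1$ lies within distance $\ell$ of an end of its gap at which $\rho=r_j$. Since the step is wide, there is a site $k$ with
\[
\rho(k)=r_j+3\ell,\qquad|k-x|\le3\ell,\qquad\Lambda_\ell(k)\subset\Lambda .
\]
This site is determined by the fixed variables. Its tameness for $\sigma^{j+1}$ depends only on couplings $\omega_{k'}$ with $r_j+2\ell<\rho(k')<r_j+4\ell$, which have not been fixed. Hence $k$ is tame with conditional probability at least $3/4$.

\emph{Step 3: a lower bound at this site.} Assume that $\sigma^{j+1}$ is admissible and put $\psi'=\tR_{\sigma^{j+1}}v$. Lemma~\ref{lem:comp}, condition (c) and $\beta^2\ge\eps$ give
\[
\|\psi'\|_\Theta\ge L^{-d}\beta,\qquad\|\psi'\|_{\Lambda^{r_j}}\le2\beta,\qquad\|\psi'\|_{\Lambda^{r_j-h}}\le\e^{\sqrt R}\beta .
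\]
Extend $\psi'$ by odd reflections, and the potential by even reflections, across $\partial\Lambda$. We apply Proposition~\ref{prop:bk} with $x_0=k+z$ and $\Omega=B(x_0,6Q+2)$, where $Q\le4\sqrt d\,\ell$. Folding $\Omega$ back into $\Lambda$ covers a subset of $\Lambda^{r_j-h}$ at most $2^d$ times. In particular the extension solves the homogeneous equation in $\Omega$. We obtain
\[
\|\psi'\|_{B(k+z,\delta)}\ge\e^{-C\sqrt R\ln\ell}\beta .
\]
The test function $\zeta(\cdot-k)\psi'$ has $H^1$-norm at most $C\beta$ by Caccioppoli's inequality. Therefore
\begin{equation}\label{eq:low}
\|u_k\psi'\|_{-1}\ge\frac{u_-\|\psi'\|_{B(k+z,\delta)}^2}{C\beta}\ge\e^{-C\sqrt R\ln\ell}\beta .
\end{equation}

\emph{Step 4: three values of one coupling.} Let $\mathcal A$ be the event that $\sigma^{j+1}$ is admissible. Let $\mathcal S$ be the event that $\tR_{\sigma^{j+1}}$ exists and
\[
F:=t^{-1}-\langle v,\tR_{\sigma^{j+1}}v\rangle\quad\text{satisfies}\quad|F|\le8\gamma\beta^2 .
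\]
By Lemma~\ref{lem:count} and Ineq.~\eqref{eq:thr}, $\{\xi_j=1\}\subset\mathcal A\cap\mathcal S$.

Take a realization in $\mathcal A$ for which $k$ is tame, and vary only $\omega_k$. By Lemma~\ref{lem:convex} and Ineq.~\eqref{eq:low}, the function $F$ is defined on all of $[a_1,a_3]$ and satisfies
\[
-F''\ge\Gamma:=\e^{-C\sqrt R\ln\ell}\beta^2 .
\]
Any three points $\tau_i\in I_i$ are at least $\kappa$ apart. Hence $F(\tau_2)$ exceeds the linear interpolation of $F(\tau_1)$ and $F(\tau_3)$ by at least $\Gamma\kappa^2/2$. This gives
\[
\max_i|F(\tau_i)|\ge\Gamma\kappa^2/4>8\gamma\beta^2 .
\]
So one of the intervals $I_i$ contains no value of $\omega_k$ for which $\mathcal S$ occurs.

By Fubini's theorem, with all probabilities conditional on $\mathcal F_j$,
\[
\PP(\mathcal S^{\rm c})\ge p\,\PP(\mathcal A\cap\{k\text{ is tame}\})\ge p\bigl(\PP(\mathcal A)-\tfrac14\bigr).
\]
Thus either $\PP(\mathcal A)\le1/2$ or $\PP(\mathcal S)\le1-p/4$. In both cases the claim follows.
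\end{proof}

\subsection{Proof of Proposition~\ref{prop:step} and Theorem~\ref{thm:wegner}}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We begin with the norm of $\cR=\cR_{\omega,\Lambda}$, which we read as $\infty$ if $E$ is an eigenvalue. For fixed $X$, $t$ and $o$, Proposition~\ref{prop:trial} and Azuma's inequality give
\begin{equation}\label{eq:azuma}
\PP\Bigl(\sum_{j<N}\xi_j\ge(1-p/8)N\Bigr)\le\e^{-cN}.
\end{equation}
Suppose that $\mathcal E_X$ occurs, that $t$ is as in Lemma~\ref{lem:t}, and that $\|\cR\|>\e^{L^{1/5}}$. We claim that the event in \eqref{eq:azuma} occurs for some offset.

First, $n_N\ge1$ for every offset. Otherwise all eigenvalues of $A_N^{-1/2}M_NA_N^{-1/2}$ have modulus greater than $1$. Lemma~\ref{lem:comp} gives $\pm(M^\omega-M_N)\le\gamma A_N$, and hence
\[
\|(M^\omega)^{-1}\|\le2\|A_N^{-1}\|\le2\gamma^{-2N}\eps^{-1}\le\e^{2R^{7/5}} .
\]
By \eqref{eq:BS} this would imply $\|\cR\|\le\e^{R^{3/2}}\le\e^{L^{1/5}}$. Since $n\ge n_0\ge\dots\ge n_N\ge1$, condition (d) fails for at most $n$ steps. Condition (b) always holds, and (a) fails for at most $J+1$ steps.

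It remains to treat (c). The matrices $T_r^\omega+\eps$ decrease with $r$ and lie between $\eps$ and $2K^2$. Call $r\in R+h\NN_0$ \emph{steep} if the inequality
\[
T_{r-h}^\omega+\eps\le\e^{\sqrt R}(T_r^\omega+\eps)
\]
fails. At a steep $r$, the quantity $\ln\det(T_r^\omega+\eps)$ drops by at least $\sqrt R$. Its total drop is at most $2nR^{7/5}$, so there are at most $2nR^{9/10}$ steep values. The $s/h$ offsets use disjoint sets of radii. Hence, for some offset, at most
\[
2nR^{9/10}h/s\le C\ell^{d+1}R^{-1/10}N=C\ell^{-d-1}N
\]
of the $r_j$ are steep. For all other $j$, Lemma~\ref{lem:comp} gives (c). Altogether $\xi_j=0$ for at most $n+J+1+C\ell^{-d-1}N\le pN/8$ steps, which proves the claim.

We sum \eqref{eq:azuma} over the offsets and integrate over $t$, using Lemma~\ref{lem:t}. This gives
\[
\PP\bigl(\mathcal E_X\cap\{\|\cR\|>\e^{L^{1/5}}\}\bigr)\le2R\,\e^{-cN}.
\]
There are at most $JL^{dJ}$ sets $X$, and $N\ge\ell$. Together with \eqref{eq:EX} we find, with probability at least $1-2L^{-J}$, that $\|\cR\|\le\e^{L^{1/5}}$ and that some $\mathcal E_X$ occurs.

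On this event we prove the decay estimate. Let $|x-y|\ge L/10$ and $f=\cR\chi_yg$ with $\|g\|=1$. The core is covered by $J$ cubes of side $6\ell+1$. So there is a cubic shell around $y$, of thickness at least $L/(20(J+1))$, which separates $x$ from $y$ and avoids the core.

Let $S$ be the part in $\Lambda$ of the middle layer of this shell, of width $5$. Iterating Lemma~\ref{lem:good} across the shell gives $\|f\|_S\le\e^{-cL\ell^{-1/2}}\|f\|$. Let $\theta$ vanish inside $S$, equal $1$ outside $S$, and vary only in the central part of $S$. Then $\theta f=-\cR[\Delta,\theta]f$, and Caccioppoli's inequality yields
\[
\|\chi_xf\|\le C\|\cR\|\,\|f\|_S\le C\e^{2L^{1/5}-cL\ell^{-1/2}}\le\e^{-L^{1/2}} .
\]
Thus $\Lambda$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wegner}]
Choose an odd $L_0\ge\max\{L_*,\ell_*(q_0+1)\}$, large enough for what follows. Put $E_*=L_0^{-\alpha/2}$ and let $E\in[-1,E_*]$.

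For odd $L\in[L_0,L_0^\alpha)$, Corollary~\ref{cor:ise} gives $H_{\omega,\Lambda_L}-E\ge L^{-1/2}$ with probability at least $1-L^{-q_0}$. The Combes--Thomas estimate then gives
\[
\|\chi_x\cR_{\omega,\Lambda_L}\chi_y\|\le CL^{1/2}\e^{-cL^{-1/4}|x-y|},
\]
so $\Lambda_L$ is good. Proposition~\ref{prop:step} with $J=q_0+1$ extends Ineq.~\eqref{eq:hyp} inductively to all odd scales above $L_0$. Given $q$, we apply the proposition once more with $J\ge q+1$.
\end{proof}

\section{Proof of localization}\label{s:loc}

We use multi-scale analysis in the following form; see \cite[Theorems 3.2.2, 3.3.1 and 3.4.1]{St01} and \cite{DS01}. The sign of $u$ plays no role in it. A support of $u$ larger than one cell only means that boxes must be separated by a fixed distance to be independent, cf.~\cite{GK01}.

\begin{proposition}\label{prop:msa}
For each $\nu>0$ there is $q>0$ with the following property. Let $I$ be a compact interval. Assume that
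\[
\PP\bigl(\dist(E,\spec H_{\omega,\Lambda_L})<\e^{-L^{1/5}}\bigr)\le L^{-q}
\]
for all $E$ in a fixed neighbourhood of $I$ and all large odd $L$. Then there is $\bar L$ such that the following holds for every interval $I'\subset I$. Suppose that for one odd multiple $L\ge\bar L$ of $3$
\[
\PP\Bigl(\forall E\in I':\ \|\chi_{\Lambda_L\setminus\Lambda_{L-2}}(H_{\omega,\Lambda_L}-E)^{-1}\chi_{\Lambda_{L/3}}\|\le\e^{-L^{9/20}}\Bigr)\ge1-L^{-q}.
\]
Then $H_\omega$ almost surely has pure point spectrum in $I'$ with exponentially decaying eigenfunctions, and \eqref{eq:dyn} holds with $I'$ in place of $I$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Fix $\nu$ and the corresponding $q$. The first hypothesis of Proposition~\ref{prop:msa} holds by Theorem~\ref{thm:wegner}. Choose a large odd multiple $L\ge\bar L$ of $3$, and partition $I$ into finitely many intervals $I'$ of length at most $\e^{-2L^{1/2}}$.

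If $\Lambda_L$ is good at the midpoint of $I'$, the resolvent identity shows that the resolvent changes by at most $\e^{-L^{1/2}}$ in norm on $I'$. The norm in the second hypothesis is then at most $2L^{2d}\e^{-L^{1/2}}\le\e^{-L^{9/20}}$. By Theorem~\ref{thm:wegner} this happens with probability at least $1-L^{-q}$. Proposition~\ref{prop:msa} applies to each $I'$, and the theorem follows by summing over the partition.
\end{proof}

\end{document}
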